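\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[An entropy proof of the Eskin--Mirzakhani theorem]
{An entropy proof of the measure classification for the $SL(2,\R)$ action on moduli space}
\author{Claude}
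\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Eskin and Mirzakhani that every ergodic probability measure on a stratum of translation surfaces invariant under the upper triangular subgroup of $SL(2,\R)$ is $SL(2,\R)$-invariant and affine.

Exponential drift is replaced by an elementary fact: the past of a stationary process of finite entropy carries only $o(n)$ information about its next $n$ symbols.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cH(\alpha)$ be a stratum of translation surfaces $(M,\omega)$. Let $\Sigma\neq\emptyset$ be the set of zeroes of $\omega$, where marked points are allowed. As in \cite{EM}, we work on a finite cover $\hat X$ of $\cH(\alpha)$ which is a manifold. We obtain it by labelling $\Sigma$ and choosing a level $3$ structure. Let $X\subset\hat X$ be the locus of surfaces of area one.

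Put $V=H^1(M,\Sigma;\R)$. The class of $\omega$ in $V\otimes\C=V\times V$ gives local coordinates on $\hat X$, the \emph{period charts}. The group $G=SL(2,\R)$ acts on $\hat X$ and preserves $X$.

\begin{definition}\label{def:affine}
An ergodic $G$-invariant probability measure $\nu$ on $X$ is \emph{affine} if, for some integer $d$, the measure on $\hat X$ given by
\begin{equation}\label{eq:cone}
d\hat\nu(sx)=s^{2d-1}\,ds\,d\nu(x)\qquad(s>0,\ x\in X)
\end{equation}
has the following property. Every point lies in a period chart in which $\hat\nu$ is a finite sum of multiples of Lebesgue measures on subspaces $L_i\otimes\C$, with $L_i\subset V$ of dimension $d$.
\end{definition}

In this situation the pairs consisting of a point and one of the local subspaces through it form a manifold. This manifold is properly immersed onto the support of $\hat\nu$, and its self-intersection set is closed and null. So we recover the conditions of \cite[Definition 1.1]{EM}. See \cite{SY} for the radial factor in \eqref{eq:cone}, and for the passage from $\hat X$ to the orbifold $\cH(\alpha)$.

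\subsection{The main theorem}
Let
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},
\]
and let $P=\{g_tu_s: s,t\in\R\}$. Our purpose is to give a new proof of \cite[Theorem 1.4]{EM}.

\begin{theorem}[Eskin--Mirzakhani]\label{thm:main}
Every ergodic $P$-invariant probability measure $\nu$ on $X$ is $G$-invariant and affine.
\end{theorem}

This theorem is the main input to the classification of orbit closures in \cite{EMM}. Its homogeneous counterparts are due to Ratner \cite{Ra} and Mozes \cite{Mo}. McMullen \cite{Mc} treated $G$-invariant measures in genus two.

\head{Earlier proofs.}
The proof in \cite{EM} develops the exponential drift of Benoist and Quint \cite{BQ} into what is now called the factorization method. Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR1} extended that method to smooth dynamics, and reproved the theorem for products of strata. These are the two proofs known to us. Both enlarge, by induction, a group which preserves the unstable conditional measures exactly. For recent work on related questions about random walks, see \cite{BZ}, \cite{BEFR2} and \cite{FV}.

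Our proof has no such induction and no drift argument. It does not use semisimplicity of the Kontsevich--Zorich cocycle, random walks, or the results of \cite{AEM}. No statement from \cite{EM} or \cite{BEFR1} is assumed. Apart from standard ergodic theory and the holomorphic dependence of periods on moduli, the inputs are Theorems \ref{thm:AGY} and \ref{thm:forni} below. Both are older than \cite{EM}.

\section{Outline of the paper}

\subsection{Some notes on the proof}
There are three steps. We indicate the source of the ideas in each.

\head{Step 1.}
In \S\ref{sec:flow}--\S\ref{sec:partone} we show that $\nu$ is $G$-invariant, and that its stable and unstable conditional measures are Lebesgue on affine subspaces. This takes the place of \cite[\S3--\S13]{EM}.

The step ends as in \cite[\S13]{EM}, with an entropy comparison in the manner of Margulis and Tomanov \cite{MT} and a positivity property which goes back to Forni \cite{Fo}. The partition we use, and the treatment of equality in the entropy bound, follow Ledrappier--Strelcyn \cite{LS} and Ledrappier--Young \cite{LY}.

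The new point is that the comparison needs only \emph{approximate} invariance of the unstable measures, along one sequence of scales, and that this is easy to obtain. Our notion of approximate invariance is a relative of Hochman's saturated subspaces \cite{Ho} and of the decomposability bundle of Alberti and Marchese \cite{AM}. The choice of scales by entropy increments is in the spirit of \cite{HS}. The near independence of past and future also underlies \cite{BPS}. Projection along one foliation, in order to exploit the variation of another, appears in \cite{Le}.

\head{Step 2.}
After Step 1, $\hat\nu$ is locally an average of Lebesgue measures on subspaces $L\otimes\C$, with respect to a measure $\theta$ on the Grassmannian. In \S\ref{sec:atom} we show that $\theta$ is atomic. The information bound of Step 1 shows that $\theta$ has dimension zero, while a count of nearby pairs shows that a non-atomic $\theta$ would have positive dimension. The count is an elementary substitute for a Margulis function (compare \cite{EMM} and \cite{AMY}).

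\head{Step 3.}
In \S\ref{sec:finite} we show that the atoms are locally finite in number. As in \cite[\S16]{EM}, we bound the mass of each sheet from below. For this we need two Hodge-theoretic facts, which for affine invariant manifolds are contained in the work of Filip \cite{Fi1}, \cite{Fi2}. Since we do not yet know that our measure is affine, we prove them directly, using subharmonicity as he does.

\subsection{Notational conventions}
In a period chart we write $x=(a,b)$, where $a$ and $b$ are the classes of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Then
\[
g_t(a,b)=(e^ta,e^{-t}b),\qquad u_s(a,b)=(a+sb,b),\qquad \bar u_s(a,b)=(a,b+sa).
\]
Let $\pi:V\to H^1(M;\R)$ be the natural map and let $V_0=\ker\pi$. Let $\ip{\cdot}{\cdot}$ be the intersection form pulled back to $V$, so that the area of $x$ is $\ip ab$. A change of chart has the form $(a,b)\mapsto(\gamma a,\gamma b)$, where $\gamma$ is an integer matrix which preserves $\ip{\cdot}{\cdot}$ and is the identity on $V_0$.

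We regard $V$ as a flat bundle, and identify its fibers along a $G$-orbit by parallel transport. A measurable object is \emph{equivariant} under a group if, for each element $g$ of the group and almost every $x$, its value at $gx$ is the transport of its value at $x$. Let
\[
W^+(x)=\{v\in V:\ip vb=0\},\qquad W^-(x)=\{v\in V:\ip av=0\}.
\]
The \emph{unstable leaf} of $x\in X$ is locally $\{(a+v,b):v\in W^+(x)\}$, and the \emph{stable leaf} is locally $\{(a,b+v):v\in W^-(x)\}$. The derivative of $g_t$ on $W^\pm$ is $e^{\pm t}$ times parallel transport.

We fix a Euclidean norm $|\cdot|$ on $V$. The factor by which a linear map $D$ multiplies volume on a subspace $S$ is written $\Jac(D|S)$. The symbol $\asymp$ means equality up to a bounded factor.

From now on $\nu$ is as in Theorem \ref{thm:main}. By the Mautner phenomenon it is ergodic for the flow $g_t$. We write $H$ for Shannon entropy and $I$ for mutual information.

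\subsection{Outline of Step 1}
The goal is the following statement. Boxes are small transversals to the flow, defined in \S\ref{sec:flow}.

\begin{theorem}\label{thm:partone}
The measure $\nu$ is $G$-invariant. There is a $G$-equivariant subbundle $L(x)\subset V$, containing $a$ and $b$, whose Lyapunov exponents have sum zero. In every box, for almost every $x$, the conditional measure on the stable plaque of $x$ is Lebesgue measure on the set of points $(a,b')$ of the plaque with $b'\in L(x)$.
\end{theorem}

Record the monodromy matrices of the successive returns of an orbit to a box. This is a stationary process of finite entropy. Its future determines the direction $p$ of $a$, and its past determines the direction $q$ of $b$. It follows that the past carries only $o(n)$ information about the first $n$ binary digits of $p$. So at suitable small scales the law of $p$ given the past looks the same as the unconditioned law of $p$.

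Let $L(x)$ be spanned by $a$ and by the directions in which these laws are nearly translation invariant. The first law is the unstable conditional measure. Hence $L$ is $P$-equivariant, and it contains the horocycle direction $b$. The second law shows that $L$ depends only on $p$, so $L$ is constant on stable plaques. Together these facts force the stable conditional measure to lie in $L$.

Let $d=\dim L$, and let $\lambda$ be the sum of the Lyapunov exponents of $L$. We obtain
\[
d+\lambda\ \le\ \text{entropy of $g_1$}\ \le\ d-\lambda .
\]
Since $L$ is $P$-equivariant, $\lambda\ge0$. So equality holds, and the theorem follows.

\section{The geodesic flow and its return map}\label{sec:flow}

\head{Two norms.}
For $v\in V\otimes\C$ let $|v|_x=\sup_\sigma|v(\sigma)|/|\omega(\sigma)|$, where $\sigma$ runs over the saddle connections of $x$. Clearly $|v|_{gx}\le\|g\|\,|v|_x$ for $g\in G$. Let $\|\cdot\|_x$ be the Hodge norm on $H^1(M;\R)$ and on its exterior powers.

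\begin{theorem}[{\cite[\S2.2]{AGY}, \cite[Proposition 5.3]{AG}}]\label{thm:AGY}
The norm $|\cdot|_x$ is continuous in $x$, and so defines a Finsler distance on $X$. If $v\in W^+(x)$ and $|v|_x<1/2$, then the segment $(a+sv,b)$, $0\le s\le1$, is defined in $X$ and stays within distance $2|v|_x$ of $x$. The same holds for $W^-$.
\end{theorem}

\begin{theorem}[{\cite[\S2]{Fo}}]\label{thm:forni}
We have $\|v\|_{gx}\le\|g\|\,\|v\|_x$ for $v\in H^1(M;\R)$ and $g\in G$. For every ergodic $g_t$-invariant probability measure, the extreme Lyapunov exponents $\pm1$ of $H^1(M;\R)$ are simple.
\end{theorem}

The exponents on $V_0$ vanish. The vectors $a$ and $b$ have exponents $-1$ and $1$, and $V=\R a\oplus W^+=\R b\oplus W^-$. So the exponents of the derivative of $g_t$ are positive on $W^+$ and negative on $W^-$. By the Oseledets theorem there are $\beta>0$ and an almost everywhere finite function $C(\cdot)$ with the following property. For $t\ge0$, the derivatives $W^-(x)\to W^-(g_tx)$ of $g_t$ and $W^+(g_tx)\to W^+(x)$ of $g_{-t}$ have norm at most
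\begin{equation}\label{eq:hyp}
\min\{1,\ C(x)e^{-\beta t},\ C(g_tx)e^{-\beta t}\}.
\end{equation}
We allow $\beta$ and $C(\cdot)$ to change from line to line.

\head{Boxes.}
Fix a relatively compact period chart around a point $x_0=(a_0,b_0)\in X$. Let
\[
E^+=\{p\in V:\ip p{b_0}=1\},\qquad E^-=\{q\in V:\ip{a_0}q=1\}.
\]
Let $B^+_\rho\subset E^+$ and $B^-_\rho\subset E^-$ be the open balls of radius $\rho$ about $a_0$ and $b_0$. For small $\rho$ we call
\[
Y_\rho=\{(p,\ q/\ip pq):p\in B^+_\rho,\ q\in B^-_\rho\}
\]
a \emph{box}, and use $(p,q)$ as coordinates on it. On a short flow box $\{g_ty:y\in Y_\rho,\ |t|<\varepsilon\}$ we have $d\nu=dm(p,q)\,dt$ for a finite measure $m$.

The \emph{stable plaques} of the box are the sets where $p$ is constant. Their affine coordinate is $b=q/\ip pq$. In the flow box, the unstable plaques are the sets where $q$ and $t+\log\ip pq$ are constant. So, in the coordinate $p$, the unstable conditional measure of $\nu$ is locally proportional to the conditional measure $m(\cdot\,|\,q)$.

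Let $U=\R_+B^+_\rho\times\R_+B^-_\rho$, an open convex subset of $V\times V$. Using the action of the positive diagonal matrices, extend the inverse of the chart to a local homeomorphism $\iota:U\to\hat X$. Suppose that $\iota':U'\to\hat X$ comes from a second box, possibly the same one, and that $\iota(z)=\iota'(z')$. Then $z'=\gamma z$ and $\iota=\iota'\circ\gamma$ near $z$, for a change of chart $\gamma$. By analytic continuation,
\begin{equation}\label{eq:glue}
\iota=\iota'\circ\gamma\quad\text{on the convex set }U\cap\gamma^{-1}U'.
\end{equation}

\head{The return map.}
Now take $x_0$ in the support of $\nu$. Let $Y=Y_\rho$, and normalize $m$ to be a probability measure. Let $T$ be the first return map of the flow to $Y$. It is ergodic for $m$. The return time $\tau$ is bounded away from zero and has finite mean $\bar\tau$.

For $x=(a,b)\in Y$ we have $Tx=(e^{\tau}\gamma a,e^{-\tau}\gamma b)$, where $\gamma=\gamma(x)$ is the monodromy along the orbit segment. Write
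\[
\gamma_n=\gamma(T^nx),\qquad \Gamma_n=\gamma_{n-1}\cdots\gamma_0 .
\]
Let $t_n$ be the time of the $n$-th return, and let $(p_n,q_n)$ be the coordinates of $T^nx$. For a matrix $\Gamma$, let $[\Gamma]$ be the partially defined map of $E^\pm$ which applies $\Gamma$ and then rescales by a positive number. Thus $p_n=[\Gamma_n]p$ and $q_n=[\Gamma_n]q$.

\begin{lemma}\label{lem:contract}
There is $C_0\ge1$ such that the following holds for small $\rho$. The map $[\Gamma_n^{-1}]$ is defined on $B^+_{2\rho}$, the map $[\Gamma_n]$ is defined on $B^-_{2\rho}$, and on these balls
\[
|[\Gamma_n^{-1}]p'-p|\le\kappa\,|p'-p_n|,\qquad |[\Gamma_n]q'-q_n|\le\kappa\,|q'-q|,
\]
where $\kappa=\min\{C_0,\ C(x)e^{-\beta n},\ C(T^nx)e^{-\beta n}\}$.
\end{lemma}

\begin{proof}
Write $p'=cp_n+v$ with $v\in W^+(T^nx)$. Then $|c-1|+|v|=O(|p'-p_n|)$. We have $e^{-t_n}\Gamma_n^{-1}p'=cp+v'$, where $v'$ is the image of $v$ under the derivative of $g_{-t_n}$. All our norms are comparable on the chart, so \eqref{eq:hyp} bounds $|v'|/|v|$ up to a constant independent of $\rho$. For small $\rho$, a positive multiple of $cp+v'$ lies in $E^+$, at distance $O(|v'|)$ from $p$. The proof for $q$ is the same.
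\end{proof}

The \emph{future} of $x$ is $(\gamma_n)_{n\ge0}$ and its \emph{past} is $(\gamma_n)_{n<0}$. They generate $\sigma$-algebras $\cF^+$ and $\cF^-$.

\begin{proposition}\label{prop:coding}
There are arbitrarily small $\rho$ for which $H(\gamma_0)<\infty$ and almost every $x\in Y$ has the following properties.
\begin{itemize}
\item[(a)] If $y\in Y$ has the same $\gamma_0,\dots,\gamma_{n-1}$ as $x$, then $|p(y)-p(x)|\le C(x)e^{-\beta n}$. If $y$ has the same $\gamma_{-n},\dots,\gamma_{-1}$, then $|q(y)-q(x)|\le C(x)e^{-\beta n}$.
\item[(b)] All points of $Y$ near $x$ with the same $p$ have the same future as $x$. All points of $Y$ near $x$ with the same $q$ have the same past as $x$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\|\gamma_0^{\pm1}\|\le Ce^\tau$, so $\log\|\gamma_0^{\pm1}\|$ is integrable. There are $e^{O(k)}$ integer matrices of norm at most $e^k$. Hence $H(\gamma_0)<\infty$. Part (a) follows from Lemma \ref{lem:contract}.

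For (b), fix a flow box $\Omega=\{g_ty:y\in Y_{\rho_0},\ |t|<\varepsilon\}$. Let $R=\max(|p-a_0|,|q-b_0|)$ on $\Omega$. The sum $\sum_n\nu\{x\in\Omega:|R(x)-\rho|<n^{-2}\}$ has finite integral in $\rho$. Choose a small $\rho<\rho_0/2$ for which it is finite. Apply the Borel--Cantelli lemma at the times $n\varepsilon$, $n\in\mathbb Z$. For almost every $x$ we get $c(x)>0$ such that
\[
|R(g_tx)-\rho|\ge c(x)(1+|t|)^{-2}\qquad\text{whenever }g_tx\in Y_{\rho_0}.
\]
The existence of such a constant is flow invariant, so this holds for $m$-almost every $x$.

Let $y$ be close to $x$ on its stable leaf. By \eqref{eq:hyp} and Theorem \ref{thm:AGY}, for $t\ge0$ the image of the segment $[x,y]$ under $g_t$ lies within $\eta e^{-\beta t}$ of $g_tx$, where $\eta\to0$ as $y\to x$. So whenever one of the two forward orbits meets $Y$, the other crosses $Y_{\rho_0}$ nearby and on the same side of $\{R=\rho\}$. Thus it also meets $Y$. At these times the segment lies in the chart, so the monodromies agree.

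The same argument applies to the unstable leaf in backward time. A point of $Y$ near $x$ with the same $q$ lies on that leaf after a small shift of time.
\end{proof}

Let $\bar\mu$ be the law of $p$, and let $\mu_x$ be the conditional law of $p$ given $\cF^-$. By (a), $p$ is $\cF^+$-measurable and $q$ is $\cF^-$-measurable. By (b), almost every fiber of $q$ is, up to a null set, a countable union of atoms of $\cF^-$. Moreover $\mu_x$ is proportional to $m(\cdot\,|\,q)$ near $p$. Likewise, the conditional measure given $\cF^+$ is proportional near $x$ to the conditional measure on the stable plaque.

Let $h$ be the entropy of the stationary process $(\gamma_n)$. As for any such process,
\begin{equation}\label{eq:process}
\begin{gathered}
H(\gamma_0,\dots,\gamma_{n-1}\mid\cF^-)=H(\gamma_{-n},\dots,\gamma_{-1}\mid\cF^+)=nh,\\
H(\gamma_0,\dots,\gamma_{n-1})=nh+o(n).
\end{gathered}
\end{equation}
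Identify $E^+$ with $\R^k$, and let $\cD_n(p)$ be the dyadic cube of side $2^{-n}$ containing $p$.

\begin{lemma}\label{lem:info}
$I(\cD_n(p);\cF^-)=o(n)$.
\end{lemma}

\begin{proof}
Let $w=(\gamma_0,\dots,\gamma_{N-1})$ with $N=\lceil n/\beta\rceil$. By \eqref{eq:process}, $I(w;\cF^-)=o(n)$. By Proposition \ref{prop:coding}(a), with probability $1-o(1)$ the word $w$ confines $p$ to a set of diameter $2^{-n}$. In any case $\cD_n(p)$ takes $2^{O(n)}$ values. So $H(\cD_n(p)\mid w)=o(n)$. Finally,
\[
I(\cD_n(p);\cF^-)\le I(w;\cF^-)+H(\cD_n(p)\mid w).\qedhere
\]
\end{proof}

\section{Asymptotic periods}\label{sec:periods}

Fix a sequence $r_j\to0$. Given a measure $\mu$ on $\R^k$ and a point $y$ of its support, write $\mu^j(A)=\mu(y+r_jA)$.

\begin{definition}
A vector $w$ is an \emph{asymptotic period} of $\mu$ at $y$ if, for every compact $K$, every open $O\supset K+w$ and every $\varepsilon>0$,
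\begin{equation}\label{eq:period}
\mu^j(K)\le\mu^j(O)+\varepsilon\,\mu^j(B(0,\varepsilon))\qquad\text{for all large }j.
\end{equation}
Let $S(\mu,y)$ be the set of vectors all of whose real multiples are asymptotic periods.
\end{definition}

The set of asymptotic periods is closed. It is also closed under addition. Indeed, if $K+w_1+w_2\subset O$, we can apply \eqref{eq:period} twice, through a compact neighborhood $K'$ of $K+w_1$ with $K'+w_2\subset O$. So $S(\mu,y)$ is a linear subspace.

This subspace depends only on the germ of $\mu$ at $y$, up to a scalar. It depends measurably on $(\mu,y)$, because it suffices to test rational $\varepsilon$ and finite unions of rational cubes. If $\mu$ is invariant near $y$ under small translations along $v$, then $v\in S(\mu,y)$.

\begin{lemma}\label{lem:periods}
Let $\phi$ be a $C^1$ diffeomorphism defined near $y$, with derivative $D$ at $y$. Let $S=S(\mu,y)$.
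\begin{itemize}
\item[(a)] $S(\phi_*\mu,\phi(y))=DS$.
\item[(b)] If $\|D^{-1}\|\le C_0$ and $C_0\ge1$, then
\[
\liminf_{j\to\infty}\frac{\mu(B(y,3C_0r_j))}{\mu(\phi^{-1}B(\phi(y),r_j))}\ \ge\ \tfrac12\,4^{-k}\Jac(D|S).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The maps $z\mapsto(\phi(y+r_jz)-\phi(y))/r_j$ and their inverses converge to $D$ and $D^{-1}$, uniformly on compact sets.

(a) Let $w$ be an asymptotic period of $\mu$, and suppose $K+Dw\subset O$. Choose a compact neighborhood $K'$ of $D^{-1}K$ and an open set $O'\supset K'+w$ with compact closure in $D^{-1}O$. Then \eqref{eq:period} for $K'$, $O'$ and a small enough $\varepsilon'$ implies \eqref{eq:period} for $\phi_*\mu$, $K$, $O$ and $\varepsilon$. This gives one inclusion, and $\phi^{-1}$ gives the other.

(b) Choose a maximal set $w_1,\dots,w_N\in S\cap B(0,C_0)$ whose images under $D$ are at mutual distance at least $4$. The balls $B(Dw_i,4)$ cover $D(S\cap B(0,C_0))$, so $N\ge4^{-k}\Jac(D|S)$. The open sets $O_i=w_i+D^{-1}B(0,2)$ are disjoint and lie in $B(0,3C_0)$.

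Let $K=D^{-1}\overline{B}(0,3/2)$. Apply \eqref{eq:period} with $\varepsilon\le1/2$ so small that $B(0,\varepsilon)\subset K$. For large $j$ we get $\mu^j(O_i)\ge\mu^j(K)/2$ for every $i$. Also $\phi^{-1}B(\phi(y),r_j)\subset y+r_jK$ for large $j$. The estimate follows.
\end{proof}

The next proposition is the key step. Its only dynamical input is Lemma \ref{lem:info}.

\begin{proposition}\label{prop:compare}
The sequence $r_j\to0$ can be chosen so that
\[
S(\mu_x,p(x))=S(\bar\mu,p(x))\qquad\text{for $m$-almost every }x.
\]
\end{proposition}

\begin{proof}
Translate all the dyadic partitions by one random vector, uniform in $[0,1]^k$ and independent of $x$. Let $I_n$ be the average of $I(\cD_n(p);\cF^-)$ over this vector. A translation changes the mutual information by $O(1)$, so $I_n=o(n)$. Also $I_n$ is nondecreasing. Hence for each $j$ we can choose $n=n_j\ge j$ with $I_{n+j}-I_{n-j}$ as small as we like. Put $r_j=2^{-n_j}$.

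Restrict $\mu_x$ and $\bar\mu$ to the cube $\cD_{n-j}(p)$, normalize them, and push them forward by $y\mapsto(y-p)/r_j$. Call the resulting probability measures $\sigma_j$ and $\bar\sigma_j$. The rescaled cube is divided into $4^{jk}$ small cubes $Q$ of side $2^{-j}$. Put
\[
\Delta_j=\sum_Q|\sigma_j(Q)-\bar\sigma_j(Q)|,\qquad \eta_j=2^{-j}4^{-jk}.
\]
By the chain rule for mutual information and Pinsker's inequality,
\[
I_{n+j}-I_{n-j}=\mathbb E\sum_Q\sigma_j(Q)\log\frac{\sigma_j(Q)}{\bar\sigma_j(Q)}\ \ge\ \tfrac12\,\mathbb E\,\Delta_j^2 .
\]
So we may choose $n_j$ with $\mathbb E\,\Delta_j\le2^{-j}\eta_j$. Then $\Delta_j/\eta_j\to0$ almost surely.

For each of the two measures, the small cube containing $0$ has mass less than $\eta_j$ with probability at most $4^{jk}\eta_j=2^{-j}$. Because of the random translation, the rescaled cube fails to contain $B(0,j)$ with probability at most $2kj2^{-j}$. By the Borel--Cantelli lemma the following therefore hold almost surely. For large $j$, the measures $\sigma_j$ and $\bar\sigma_j$ are proportional on $B(0,j)$ to $\mu_x^j$ and $\bar\mu^j$ respectively. And for every $\varepsilon>0$,
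\begin{equation}\label{eq:negligible}
\Delta_j=o\big(\sigma_j(B(0,\varepsilon))\big),\qquad \Delta_j=o\big(\bar\sigma_j(B(0,\varepsilon))\big).
\end{equation}

Let $w$ be an asymptotic period of $\mu_x$ at $p$. Let $K+w\subset O$ and $0<\varepsilon<1$. Choose a compact neighborhood $K'$ of $K$ and an open set $O'\supset K'+w$ with compact closure in $O$. The diameter of the small cubes tends to zero, so for large $j$
\begin{align*}
\bar\sigma_j(K)\le\sigma_j(K')+\Delta_j
&\le\sigma_j(O')+\tfrac\varepsilon2\,\sigma_j(B(0,\tfrac\varepsilon2))+\Delta_j\\
&\le\bar\sigma_j(O)+\tfrac\varepsilon2\,\bar\sigma_j(B(0,\varepsilon))+3\Delta_j .
\end{align*}
By \eqref{eq:negligible}, $w$ is an asymptotic period of $\bar\mu$ at $p$. The converse is proved in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm:partone}}\label{sec:partone}

We fix the sequence $r_j$ given by Proposition \ref{prop:compare}.

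\subsection{The subbundle $L$}
For almost every $x\in X$, the conditional measure of $\nu$ on the local unstable leaf defines a germ $\nu_x^+$ at $0\in W^+(x)$, up to a scalar. Put
\[
L(x)=S(\nu_x^+,0)\oplus\R a .
\]

\begin{lemma}\label{lem:L}
The subbundle $L$ is $P$-equivariant, and $b\in L(x)$. On $Y$, the subspace $L(x)$ is almost everywhere a function of $p$.
\end{lemma}

\begin{proof}
The map $u_s$ preserves $\nu$, and it translates each unstable leaf by $sb$. So the conditional measures are locally invariant under these translations, and $b\in S(\nu_x^+,0)$.

Each element of $P$ preserves $\nu$ and permutes the unstable leaves. Its derivative along a leaf is a scalar times parallel transport. By Lemma \ref{lem:periods}(a), $S(\nu_x^+,0)$ is $P$-equivariant. Since $u_s$ changes $a$ by a multiple of $b$, so is $L$.

The radial projection $a\mapsto p$ takes the unstable conditional measure to a multiple of the germ of $\mu_x$. Modulo $\R a$, its derivative is a nonzero scalar. So Lemma \ref{lem:periods}(a) and Proposition \ref{prop:compare} give
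\begin{equation}\label{eq:L}
L(x)=S(\mu_x,p)\oplus\R p=S(\bar\mu,p)\oplus\R p .
\end{equation}
This holds almost everywhere in the flow box, and defines $L$ almost everywhere on $Y$. The last expression depends only on $p$.
\end{proof}

By ergodicity, $d=\dim L$ is constant. Let $\lambda$ be the sum of the Lyapunov exponents of parallel transport on $L$. By the ergodic theorem,
\begin{equation}\label{eq:lambda}
\int\log\Jac(\Gamma_n|L)\,dm=n\bar\tau\lambda .
\end{equation}
Since $L$ is $P$-equivariant, Proposition \ref{prop:positive} gives $\lambda\ge0$.

\subsection{The two entropy estimates}

\begin{proposition}\label{prop:lower}
$h\ge\bar\tau(d+\lambda)$.
\end{proposition}

\begin{proof}
Let $\mu$ be a probability measure on $\R^k$. The integral of $1/\mu(B(y,r))$ with respect to $\mu$, over a set of diameter less than $r$, is at most $1$. This has two consequences. First, $f_r(x)=-\log\mu_x(B(p,r))$ is integrable. Second, by Fubini's theorem, $\int\mu(B(y,3C_0r))/\mu(B(y,r))\,d\mu(y)$ is bounded in terms of $k$ and $C_0$. So by Jensen's inequality,
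\begin{equation}\label{eq:doubling}
\int(f_r-f_{3C_0r})\,dm\le C_1\qquad\text{for all }r>0.
\end{equation}

Fix $n$ and let $r<\rho$. Put $A_r(x)=[\Gamma_n^{-1}]B(p_n,r)$. Let $\Pi(x)$ be the conditional probability, given $\cF^-$, of the word $(\gamma_0(x),\dots,\gamma_{n-1}(x))$. The past of $T^nx$ consists of this word and the past of $x$. Hence
\[
\mu_{T^nx}(B(p_n,r))\le\mu_x(A_r(x))/\Pi(x).
\]
Take logarithms and integrate. Using the invariance of $m$, \eqref{eq:process} and \eqref{eq:doubling}, we get
\[
\int\log\frac{\mu_x(B(p,3C_0r))}{\mu_x(A_r(x))}\,dm(x)\le nh+C_1 .
\]
The integrand is nonnegative by Lemma \ref{lem:contract}.

Let $D$ be the derivative of $[\Gamma_n]$ at $p$. Then $\|D^{-1}\|\le C_0$, again by Lemma \ref{lem:contract}. Take $r=r_j$ and let $j\to\infty$. Fatou's lemma and Lemma \ref{lem:periods}(b) give
\[
\int\log\Jac\big(D|S(\mu_x,p)\big)\,dm\le nh+C_2,
\]
with $C_2$ independent of $n$.

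The linear map $e^{t_n}\Gamma_n$ takes $p$ to $p_n$, and agrees with $D$ modulo $\R p_n$. By \eqref{eq:L}, the last Jacobian is therefore $\asymp e^{dt_n}\Jac(\Gamma_n|L)$, uniformly in $x$ and $n$. Now use \eqref{eq:lambda}, divide by $n$, and let $n\to\infty$.
\end{proof}

For $x\in Y$, let $\mathcal A(x)$ be the set of $b'\in L(x)$ such that $(p,b')$ is a point of $Y$ with the same future as $x$. It lies in the affine space $\{b'\in L(x):\ip p{b'}=1\}$. Let $\vol(x)$ be its Lebesgue measure in that space.

By Lemma \ref{lem:L}, $\mathcal A(x)$ is $\cF^+$-measurable, and it carries the conditional law of $b$ given $\cF^+$. By Proposition \ref{prop:coding}(b), $0<\vol(x)<\infty$.

\begin{proposition}\label{prop:upper}
We have $h\le\bar\tau(d-\lambda)$. If equality holds, then the conditional law of $b$ given $\cF^+$ is normalized Lebesgue measure on $\mathcal A(x)$.
\end{proposition}

\begin{proof}
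The time $t_n$ is determined by $p$ and $\Gamma_n$. So $T^n$ acts on $\mathcal A(x)$ by the single linear map $e^{-t_n}\Gamma_n$. This map carries the linear form $\ip p\cdot$ on $L(x)$ to the form $\ip{p_n}\cdot$ on $L(T^nx)$, and both forms have norm $\asymp1$. Its Jacobian $J_n(x)$ on $\mathcal A(x)$ is therefore $\asymp e^{-dt_n}\Jac(\Gamma_n|L)$. Since $J_n$ is a multiplicative cocycle, \eqref{eq:lambda} gives $\int\log J_n\,dm=n\bar\tau(\lambda-d)$.

Let $w(x)=(\gamma_{-n}(x),\dots,\gamma_{-1}(x))$. For a word $w$ of length $n$, let $\Pi_x(w)$ be the conditional probability given $\cF^+$ that $w(\cdot)=w$. Let $\Pi'_x(w)$ be the proportion of the volume of $\mathcal A(x)$ on which $w(\cdot)=w$. Then $\sum_w\Pi'_x(w)\le1$. The part of $\mathcal A(x)$ with word $w(x)$ is the image of $\mathcal A(T^{-n}x)$, so
\[
\Pi'_x(w(x))=J_n(T^{-n}x)\,\frac{\vol(T^{-n}x)}{\vol(x)}\le1 .
\]
A measurable coboundary which is bounded above by an integrable function has integral zero \cite[Proposition 2.2]{LS}. Together with \eqref{eq:process}, this gives
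\[
nh-n\bar\tau(d-\lambda)=\int\log\frac{\Pi'_x(w(x))}{\Pi_x(w(x))}\,dm
=\int\sum_w\Pi_x(w)\log\frac{\Pi'_x(w)}{\Pi_x(w)}\,dm .
\]
By Jensen's inequality the right side is at most $0$, with equality only if $\Pi_x=\Pi_x'$ almost surely. In that case the two measures on $\mathcal A(x)$ give the same mass to every past word of every length. The corresponding sets shrink to points almost everywhere, by Proposition \ref{prop:coding}(a). So the two measures are equal.
\end{proof}

\subsection{Completion of the proof}
We have
\[
\bar\tau(d+\lambda)\le h\le\bar\tau(d-\lambda),\qquad\lambda\ge0 .
\]
So $\lambda=0$, and equality holds in Proposition \ref{prop:upper}. Hence there are $\delta>0$ and a set $Y^\delta\subset Y$ of positive measure with the following property. For $y\in Y^\delta$, the stable plaque contains the ball of radius $\delta$ about $y$, and on that ball the conditional measure is a multiple of Lebesgue measure along $L(y)$.

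Now take any box. For almost every $x$ in it, $g_tx\in Y^\delta$ for arbitrarily large $t$. By \eqref{eq:hyp} and \eqref{eq:glue}, for large such $t$ the map $g_t$ sends the whole stable plaque of $x$ affinely into the $\delta$-ball about $g_tx$. The maps between the two boxes given by \eqref{eq:glue} are countable in number. They preserve the transverse measure, and so they match conditional measures almost everywhere, up to scalars. Thus the conditional measure on the whole plaque of $x$ is Lebesgue along $L(x)$. In particular $L$ is almost everywhere constant on the plaque.

The map $\bar u_s$ translates each stable leaf by $sa$, and $a\in L(x)$. So $\nu$ is invariant under $\bar u_s$, and $L$ is equivariant under $\bar u_s$. These elements and $P$ generate $G$. This proves Theorem \ref{thm:partone}.\qed

\section{The transverse measure}\label{sec:atom}

Define $\hat\nu$ by \eqref{eq:cone} with $d=\dim L$. Extend $L$ to $\hat X$ by $L(sx)=L(x)$. Given a box and a subspace $L$ which meets both balls $B^\pm_\rho$, let $\ell^\pm_L$ be normalized Lebesgue measure on $L\cap B_\rho^\pm$.

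\begin{lemma}\label{lem:product}
For every box there is a finite measure $\theta$, on the set of $d$-dimensional subspaces which meet both balls, such that
\begin{equation}\label{eq:product}
\ip pq^d\,m=\int\ell_L^+\times\ell_L^-\,d\theta(L),\qquad
\iota^*\hat\nu=\int c(L)\,\Leb_{(L\times L)\cap U}\,d\theta(L).
\end{equation}
Here $c$ is positive and continuous. Both formulas are disintegrations over the map $x\mapsto L(x)$.
\end{lemma}

\begin{proof}
In the coordinate $q$, Lebesgue measure on $\{b\in L:\ip pb=1\}$ has density proportional to $\ip pq^{-d}$. Consider the measure $\ip pq^d\,m$. By Theorem \ref{thm:partone}, $L$ is a function of $p$, and the law of $q$ given $p$ is $\ell_L^-$.

The rotation $(a,b)\mapsto(b,-a)$ preserves $\nu$ and $L$. It takes boxes to boxes and exchanges the roles of $p$ and $q$. So $L$ is also a function of $q$, and the law of $p$ given $q$ is $\ell^+_L$. Hence, given $L$, the variables $p$ and $q$ are independent with laws $\ell_L^\pm$. This is the first formula.

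At the point $(\sigma p,\sigma'q)\in U$ the area is $\sigma\sigma'\ip pq$. So $\iota^*\hat\nu$ is a constant multiple of
\[
\ip pq^d\,dm(p,q)\ \sigma^{d-1}d\sigma\ \sigma'^{\,d-1}d\sigma' .
\]
The second formula follows by using polar coordinates on $L$.
\end{proof}

\begin{proposition}\label{prop:atomic}
For every box, the measure $\theta$ is purely atomic.
\end{proposition}

We first work with the box $Y$ of \S\ref{sec:flow}. Let $Y'=Y_{\rho/2}$. Let $\cK$ be the compact set of $d$-dimensional subspaces which meet the closures of both balls $B^\pm_{3\rho/4}$. For $L\in\cK$ we have $c(L)\asymp1$, and each $L\cap B^\pm_\rho$ is a ball of radius at least $\rho/4$.

Let $\dist(L,L')$ be the largest distance from a unit vector of $L$ to $L'$. Every subspace close enough to some $L(x)$ with $x\in Y'$ belongs to $\cK$. We consider pairs $(x,L')$, with the finite measure $\Theta=m|_{Y'}\times\theta$.

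\begin{lemma}\label{lem:transverse}
For $r,s>0$,
\[
\Theta\big\{\dist(L(x),L')\ge s,\ \ \min(\dist(p,L'),\dist(q,L'))\le r\big\}\le Cr/s .
\]
\end{lemma}

\begin{proof}
Fix $L\in\cK$ and $L'$ at distance at least $s$ from $L$. There is a linear form of norm one which vanishes on $L'$ and has norm at least $s$ on $L$. On the ball $L\cap B^\pm_\rho$ it is an affine function, and the supremum of its absolute value is at least a constant times $s$. The set where its absolute value is at most $r$ thus has $\ell_L^\pm$-measure $O(r/s)$. Now integrate, using \eqref{eq:product}.
\end{proof}

\begin{lemma}\label{lem:zerodim}
For every $\varepsilon>0$,
\[
m\big\{x\in Y':\ \theta\{L':\dist(p,L')\le r\}<r^\varepsilon\big\}\to0\qquad\text{as }r\to0 .
\]
\end{lemma}

\begin{proof}
Let $i_n=\log\big(\mu_x(\cD_n(p))/\bar\mu(\cD_n(p))\big)$. By Lemma \ref{lem:info}, $\int i_n\,dm=o(n)$. Also $\int e^{-i_n}dm\le1$. Hence $\int|i_n|\,dm=o(n)$.

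The subspace $L(x)$ is a function of $q$, and so is $\cF^-$-measurable. Thus $\mu_x$ is carried by $L(x)\cap B^+_\rho$, which meets $O(2^{(d-1)n})$ dyadic cubes. With probability tending to one we therefore have $\mu_x(\cD_n(p))\ge2^{-(d-1+\varepsilon/4)n}$. By the bound on $i_n$, we also have $\bar\mu(\cD_n(p))\ge2^{-(d-1+\varepsilon/2)n}$ with probability tending to one.

On the other hand, for $x\in Y'$ and small $r$, \eqref{eq:product} gives
\[
\bar\mu(B(p,r))\le Cr^{d-1}\,\theta\{L':\dist(p,L')\le r\}.
\]
Take the least $n$ for which the dyadic cubes have diameter less than $r$.
\end{proof}

\head{Motivation.}
Consider a pair of subspaces at distance $r$, and flow until their distance is $r^{1/2}$. The point $q$ is then still within $O(r)$ of the second subspace. By Lemma \ref{lem:transverse}, such configurations have measure $O(r^{1/2})$. There are only $O(\log(1/r))$ possible stopping times, so we can afford to sum over all of them.

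\begin{lemma}\label{lem:posdim}
There is a set $Z\subset Y'$ of positive measure such that, for small $r$,
\[
\Theta\{x\in Z,\ 0<\dist(L(x),L')\le r\}\le r^{1/3}.
\]
\end{lemma}

\begin{proof}
In this proof $T$, $\gamma_n$, $\Gamma_n$, $p_n$ and $q_n$ refer to the successive returns to $Y'$. These form a subsequence of the returns to $Y$, so Lemma \ref{lem:contract} still applies. Write $L_n=L(T^nx)$.

Recall that $\lambda=0$. By the theorems of Birkhoff and Egorov there is a set $Z$ of positive measure on which $C(x)$ is bounded and, uniformly,
\begin{equation}\label{eq:egorov}
\max_{0\le i\le n}\Big(\log\|\gamma_i\|+\log\|\gamma_i^{-1}\|+|\log\Jac(\Gamma_i|L_0)|\Big)=o(n).
\end{equation}
By summation over dyadic scales, it is enough to show that the pairs with $x\in Z$ and $r/2<\dist(L_0,L')\le r$ have measure at most $r^{1/2-o(1)}$. By Lemma \ref{lem:transverse}, those with $\dist(p,L')\le r^2$ have measure $O(r)$. We discard them. For each remaining pair, let $n\ge1$ be the least integer with $\dist(L_n,\Gamma_nL')\ge r^{1/2}$.

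\emph{The stopping time.} Suppose $\dist(L_i,\Gamma_iL')<r^{1/2}$. Then $\Gamma_iL'$ meets $B^+_\rho$. By Lemma \ref{lem:contract}, $L'$ contains a point within $Ce^{-\beta i}$ of $p$, so $r^2\le Ce^{-\beta i}$. Hence $n$ exists, and $n=O(\log(1/r))$.

The action of $\gamma$ on the Grassmannian and the function $\log\Jac(\gamma|\,\cdot\,)$ have Lipschitz constants bounded by a polynomial in $\|\gamma\|\,\|\gamma^{-1}\|$. For $\gamma_0,\dots,\gamma_{n-1}$ these constants are $r^{-o(1)}$, by \eqref{eq:egorov}. Comparing $\Gamma_iL'$ with $L_i$ for $i<n$, we get
\begin{equation}\label{eq:stop}
\dist(L_n,\Gamma_nL')\le r^{1/2-o(1)},\qquad
\Jac(\Gamma_n|L')\le2\Jac(\Gamma_n|L_0)\le r^{-o(1)}.
\end{equation}
In particular $L'$ and $\Gamma_nL'$ both lie in $\cK$.

The subspace $L'$ contains a point $q'\in B^-_\rho$ within $O(r)$ of $q$. By Lemma \ref{lem:contract}, the point $[\Gamma_n]q'$ is within $O(r)$ of $q_n$. So the pair $(T^nx,\Gamma_nL')$ belongs to the set
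\[
\mathcal E=\{(y,L''):\ \dist(L(y),L'')\ge r^{1/2},\ \dist(q(y),L'')\le Cr\}.
\]
By Lemma \ref{lem:transverse}, $\Theta(\mathcal E)=O(r^{1/2})$.

\emph{The change of measure.} By \eqref{eq:stop}, $\Gamma_nL'$ contains a point $p'\in B_\rho^+$ close to $p_n$. By Lemma \ref{lem:contract}, the point $[\Gamma_n^{-1}]p'$ is close to $p$, and so lies in $B^+_\rho$. Thus $L'\times L'$ meets $U\cap\Gamma_n^{-1}U$, at the point $([\Gamma_n^{-1}]p',q')$.

By \eqref{eq:glue}, the matrix $\Gamma_n$ carries $\iota^*\hat\nu$ on $U\cap\Gamma_n^{-1}U$ to $\iota^*\hat\nu$ on $\Gamma_nU\cap U$, and it respects the subbundle $L$. By uniqueness of the disintegration \eqref{eq:product},
\[
c(L')\,d\theta(L')=\Jac(\Gamma_n|L')^2\,c(\Gamma_nL')\,d\theta(\Gamma_nL')
\]
on the set of $L'$ for which $L'\times L'$ meets $U\cap\Gamma_n^{-1}U$.

Fix $n$, and let $\mathcal L_x$ be the set of $L'$ for which $(x,L')$ is a remaining pair with stopping time $n$. The last formula and \eqref{eq:stop} give $\theta(\mathcal L_x)\le r^{-o(1)}\theta(\Gamma_n\mathcal L_x)$. Integrate over $x$. Since $T^n$ preserves $m|_{Y'}$, the pairs with stopping time $n$ have measure at most $r^{-o(1)}\Theta(\mathcal E)$. Summing over the $O(\log(1/r))$ values of $n$ completes the proof.
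\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:atomic}]
Suppose that the measure $\theta$ of the box $Y$ has no atom. Then the pairs with $L'=L(x)$ form a null set. Divide the other pairs according to whether $\dist(L(x),L')$ exceeds $r^{1/2}$. Lemmas \ref{lem:transverse} and \ref{lem:posdim} give
\[
\Theta\{x\in Z,\ \dist(p,L')\le r\}\le Cr^{1/2}+r^{1/6}.
\]
By Lemma \ref{lem:zerodim}, the left side is at least $\frac12m(Z)\,r^{1/7}$ for small $r$. This is a contradiction, so $\theta$ has an atom.

Consider the set of $x$ such that $\hat\nu$ gives positive mass to every neighborhood of $x$ in $L(x)\times L(x)$. By \eqref{eq:product}, in any box this set agrees almost everywhere with the set where $L(x)$ is an atom of $\theta$. It is $G$-invariant up to null sets and has positive measure. So it has full measure.
\end{proof}

\section{Local finiteness}\label{sec:finite}

We now know that $\hat\nu$ is locally a countable sum of multiples of Lebesgue measures on \emph{sheets} $L\times L$. It remains to show that the sum is locally finite.

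Let $\pm\xi(x)\in\bigwedge^dL(x)$ be defined by the following condition: on the sheet of $x$, the measure $\hat\nu$ is the square of the Haar measure of $L(x)$ which gives $\xi(x)$ volume one. Then $\pm\xi$ is constant on each sheet. It is $G$-equivariant, because $G$ preserves $\hat\nu$ and acts on $L\times L$ with determinant one. We must bound $\xi$ on compact sets.

The monodromy is trivial on $V_0$. So by ergodicity $L_{\rm rel}=L(x)\cap V_0$ is a fixed subspace. Fix a generator $\xi_0$ of its top exterior power, and write $\xi=\xi_0\wedge\xi_1$. Put $\zeta=\pi(\xi_1)$. This generator of the top exterior power of $\pi L$ is well defined and equivariant, up to sign. We will bound separately the size of $\zeta$ and the slope of $L$ over $\pi L$.

Both bounds use the following lemma, a discrete form of Yau's cutoff argument \cite{Y}.

\begin{lemma}\label{lem:liouville}
Let $0\le f\le F<\infty$ be measurable $SO(2)$-invariant functions on $(X,\nu)$. Suppose that almost everywhere
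\[
|F(g_1x)-F(x)|\le C,\qquad f(x)\le\int_{SO(2)}f(g_1kx)\,dk .
\]
Then $f$ is almost everywhere constant.
\end{lemma}

\begin{proof}
For $R>1$ let $\chi=\max(1-F/R,0)$. Write $f'=f\circ g_1$ and $\chi'=\chi\circ g_1$. Wherever $\chi$ or $\chi'$ is nonzero, both $f$ and $f'$ are at most $R+C$. So all the integrands below are bounded.

By the hypothesis and rotation invariance, $\int\chi^2f\,(f'-f)\,d\nu\ge0$. Since $g_{-1}$ is conjugate to $g_1$ by a rotation, also $\int\chi'^2f'\,(f-f')\,d\nu\ge0$. Add these inequalities and use the identity
\[
(\chi'^2f'-\chi^2f)(f'-f)=(\chi'f'-\chi f)^2-ff'(\chi'-\chi)^2 .
\]
We obtain
\[
\int(\chi'f'-\chi f)^2\,d\nu\le\int ff'(\chi'-\chi)^2\,d\nu .
\]
Since $|\chi'-\chi|\le C/R$, the integrand on the right is uniformly bounded and tends to zero pointwise as $R\to\infty$. By Fatou's lemma $f'=f$ almost everywhere. As $g_1$ and $SO(2)$ generate $G$, the function $f$ is constant.
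\end{proof}

The second hypothesis is the submean inequality on a circle in the Teichm\"uller disc $SO(2)\backslash G$ of $x$. Suppose that $f$ is built from equivariant data, and that transporting these data over the disc yields a subharmonic function. Then the hypothesis holds by Fubini's theorem.

Let $*_x$ be the Hodge star operator on $H^1(M;\R)$. Thus $*_x\pi(a)=\pi(b)$.

\begin{lemma}\label{lem:absolute}
The function $\|\zeta(x)\|_x$ is almost everywhere constant, and $\pi L(x)$ is $*_x$-invariant for almost every $x$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:psh} and Theorem \ref{thm:forni}, Lemma \ref{lem:liouville} applies to $f=F=\log(1+\|\zeta(x)\|_x)$. This proves the first assertion.

By continuity, $\|\zeta\|_x$ is then constant on each sheet. A sheet is a connected complex manifold, so by Lemma \ref{lem:psh} the subspace $*_x\pi L$ is constant on it. This subspace contains $\pi(b)$ for every point $(a,b)$ of the sheet. These vectors span $\pi L$. Hence $*_x\pi L=\pi L$.
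\end{proof}

Let $\ell(x)$ be the length of the shortest saddle connection of $x$. For a holomorphic $1$-form $\eta$, we write $\|\eta\|$ for its $L^2$ norm and $[\eta]\in V\otimes\C$ for its class.

\begin{lemma}\label{lem:systole}
We have $|[\eta]|_x\le C\|\eta\|/\ell(x)$, where $C$ depends only on the stratum.
\end{lemma}

\begin{proof}
Write $\ell=\ell(x)$. Each point of $\Sigma$ is the center of an embedded cone of radius $\ell/2$. Each point at distance at least $\ell/4$ from $\Sigma$ is the center of an embedded flat disc of radius $\ell/4$. Indeed, otherwise there would be a cylinder of circumference less than $\ell/2$, bounded by saddle connections.

Cut a saddle connection $\sigma$ into $O(|\omega(\sigma)|/\ell)$ pieces of length at most $\ell/16$. Each piece lies in one of these cones or discs, within three quarters of its radius. By Cauchy's estimates in a conformal coordinate, the integral of $\eta$ over the piece is $O(\|\eta\|)$.
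\end{proof}

Fix a linear form $\delta$ on $V_0$ which vanishes on $L_{\rm rel}$. Extend it to a form $\delta_x$ on $V_0+L(x)=\pi^{-1}(\pi L(x))$ by declaring it to be zero on $L(x)$. This extension is equivariant. Define the \emph{slope}
\[
s_\delta(x)=\sup\big\{|\delta_x([\eta])|:\ \eta\text{ holomorphic},\ \pi[\eta]\in\pi L(x)\otimes\C,\ \|\eta\|\le1\big\}.
\]

\begin{lemma}\label{lem:slope}
The function $s_\delta$ is essentially bounded.
\end{lemma}

\begin{proof}
Let $N(x)$ be the norm of $\delta_x$ with respect to $|\cdot|_x$. By Lemma \ref{lem:systole}, $s_\delta\le CN/\ell$. Put $f=\log^+s_\delta$ and $F=\log^+(CN/\ell)$. Then $0\le f\le F$ and $|F\circ g_1-F|\le2$. By Lemma \ref{lem:liouville}, it remains to check subharmonicity.

Transport $L(x)$ and $\delta_x$ over the Teichm\"uller disc of a typical point $x$. The Riemann surface and the points of $\Sigma$ vary holomorphically with the parameter $z$ of the disc. By Lemma \ref{lem:absolute} and continuity, $\pi L$ is $*_z$-invariant for every $z$. In particular $\pi L$ is symplectic.

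Choose a symplectic basis $e_i,e_i'$ of $\pi L$. The holomorphic forms with absolute class in $\pi L\otimes\C$ have a basis $\eta_i(z)$ with
\[
\pi[\eta_i(z)]=e_i+\sum_j\Omega_{ij}(z)\,e_j' .
\]
These forms depend holomorphically on $z$, and $\Omega(z)$ is symmetric with positive definite imaginary part. For a constant vector $c\ne0$, let $\eta_c=\sum c_i\eta_i$. Then $\delta_x([\eta_c])$ is holomorphic in $z$. Also $\|\eta_c\|^2$ is a constant multiple of $\bar c^{\,t}(\operatorname{Im}\Omega)\,c$, which is a positive harmonic function. So $\log|\delta_x([\eta_c])|-\log\|\eta_c\|$ is subharmonic or identically $-\infty$.

On the disc, $f$ is the supremum of $0$ and these functions. It is continuous, and hence subharmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Invariance under $G$ is part of Theorem \ref{thm:partone}. Work in a relatively compact period chart, and let $x$ be a typical point in it. Let $v_1,v_2,\dots$ be a Hodge orthonormal basis of $\pi L(x)$.

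By Lemma \ref{lem:absolute}, $v_i=\pi\operatorname{Re}[\eta_i]$ for a holomorphic form $\eta_i$ of bounded norm with $\pi[\eta_i]\in\pi L(x)\otimes\C$. The class $\operatorname{Re}[\eta_i]\in V_0+L(x)$ is bounded, by Lemma \ref{lem:systole}. Its image in
\[
(V_0+L(x))/L(x)=V_0/L_{\rm rel}
\]
is also bounded, by Lemma \ref{lem:slope} applied to a basis of the forms $\delta$. Subtracting a bounded element of $V_0$, we obtain a bounded lift $\tilde v_i\in L(x)$ of $v_i$. Therefore
\[
\xi(x)=\pm\|\zeta(x)\|_x\ \xi_0\wedge\tilde v_1\wedge\tilde v_2\wedge\cdots
\]
is essentially bounded on the chart.

So on every sheet in the chart, the density of $\hat\nu$ with respect to Euclidean volume is bounded below by one positive constant. Take a small ball in the chart. Every sheet which meets it gives a definite mass to the concentric ball of twice the radius. The latter ball has finite measure, so there are only finitely many such sheets. Thus $\nu$ is affine.
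\end{proof}

\appendix

\section{Subharmonicity of the Hodge norm}

The results of this appendix are known. For isotropic subspaces, the subharmonicity in Lemma \ref{lem:psh} is due to Forni \cite{Fo}. Proposition \ref{prop:positive} is proved in \cite[Appendix A]{EM} by a different computation.

\begin{lemma}\label{lem:psh}
Let $\zeta$ generate the top exterior power of a subspace $E\subset H^1(M;\R)$. Suppose that a marked Riemann surface varies holomorphically with a point $z$ of a connected complex manifold. Then $\log\|\zeta\|_z$ is plurisubharmonic. If it is constant, then $*_zE$ does not depend on $z$.
\end{lemma}

\begin{proof}
The period map $z\mapsto *_z$ is holomorphic, with values in Siegel space. This is the Hermitian symmetric space of complex structures $*$ compatible with the intersection form, each of which defines an inner product $(v,w)=\ip v{*w}$.

A tangent vector at $*$ is a self-adjoint element $Q$ of the symplectic Lie algebra. Along the corresponding geodesic the norm is $\|e^{sQ}v\|$, and the complex structure is $*\,e^{2sQ}$. If $\|\zeta\|=1$, then
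\[
\frac{d^2}{ds^2}\Big|_{s=0}\log\|e^{sQ}\zeta\|=2\big(\|Q\zeta\|^2-(Q\zeta,\zeta)^2\big)\ge0 ,
\]
where $Q$ acts on multivectors as a derivation. Equality holds exactly when $\zeta$ is an eigenvector, that is, when $QE\subset E$.

On a K\"ahler manifold, the Levi form in a complex direction is a positive multiple of the sum of the Hessians in two orthogonal real directions spanning it. So $\log\|\zeta\|$ is plurisubharmonic on Siegel space, and hence in $z$.

If it is constant in $z$, then $QE\subset E$ for every $Q$ in the image of the derivative of the period map. For $v\in E$, the derivative of $*_zv$ is then $2*_zQv\in *_zE$. So $*_zE$ is constant.
\end{proof}

\begin{proposition}\label{prop:positive}
Let $\nu$ be an ergodic $P$-invariant probability measure, and let $L\subset V$ be a $P$-equivariant subbundle. Then the sum $\lambda$ of the Lyapunov exponents of $L$ is nonnegative.
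\end{proposition}

\begin{proof}
The exponents on $L\cap V_0$ vanish, so $\lambda$ is also the sum of the exponents of $\pi L$. Let $\zeta$ generate the top exterior power of $\pi L(x)$, and put
\[
\varphi_x(g)=\log\big(\|\zeta\|_{gx}/\|\zeta\|_x\big).
\]
By Theorem \ref{thm:forni}, this is bounded uniformly in $x$ when $g$ stays in a compact set. For $g,g'\in P$ we have $\varphi_x(g'g)=\varphi_{gx}(g')+\varphi_x(g)$ almost everywhere. So $\psi(g)=\int\varphi_x(g)\,d\nu(x)$ is a continuous homomorphism $P\to\R$. Hence $\psi(g_tu_s)=\lambda t$.

Identify $P$ with the Teichm\"uller disc by $z=(g_tu_s)^{-1}\cdot i=-s+ie^{-2t}$. Then $\psi=-\frac\lambda2\log\operatorname{Im}z$. Each $\varphi_x$ is subharmonic by Lemma \ref{lem:psh}, and therefore so is $\psi$. Since $\Delta\psi=\lambda/(2(\operatorname{Im}z)^2)$, we get $\lambda\ge0$.
\end{proof}

\end{document}
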